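\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bba}{\mathbb{A}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\Qb}{\overline{\bbq}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Div}{Div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\title[Tate--Shafarevich groups over large extensions]
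{Tate--Shafarevich groups and the rank of abelian varieties over large
extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 12E30, 14G12}

\begin{document}

\begin{abstract}
Let $K$ be the subfield of $\Qb$ fixed by an arbitrary finite set of
automorphisms, and let $A/K$ be an abelian variety. We prove that the
Tate--Shafarevich group of $A$ over $K$ is divisible, and that its
$\ell$-primary part vanishes if $A$ is geometrically an isogeny factor
of a product of Jacobians of cyclic covers of the line of prime degree
$\ell$. For such $A$ this determines $A(K)$ modulo every power of
$\ell$, and it implies that $A(K)$ has infinite rank. It gives the
Hasse principle over $K$ for torsors of $2$-power order under all
abelian surfaces and all hyperelliptic Jacobians, and for the
associated Kummer varieties. The proof uses higher order Fourier
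analysis of multiplicative functions and an ergodic theorem on the
ad\`eles.
\end{abstract}

\maketitle

\section{Introduction}

Call a subfield $K\subset\Qb$ \emph{finitary} if $G_K=\Gal(\Qb/K)$ is
topologically finitely generated, that is, if $K$ is the fixed field
of some $\sigma_1,\dots,\sigma_e\in G_\bbq$. Our starting point is the
number field case of a conjecture of Larsen \cite{larsen}.

\medskip
\noindent{\bf Conjecture.} A non-zero abelian variety over a finitary
field $K$ has infinite rank over $K$.
\medskip

\noindent Breuer and Im \cite{BI} used Heegner points to treat modular
elliptic curves when $e=1$. Im and Larsen have since proved the
conjecture
\begin{enumerate}
\item for all abelian varieties when $e=1$ \cite{IL1},
\item for Jacobians of hyperelliptic curves all of whose Weierstrass
points are $K$-rational \cite{IL2}, and
\item for all elliptic curves \cite{IL3}.
\end{enumerate}

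Behind the conjecture lies a stronger question. By a theorem of Jarden
(see \cite{FJ}), for almost all $(\sigma_1,\dots,\sigma_e)$ every
geometrically integral variety over $K$ has a rational point. This
cannot hold for all tuples, because there may be local obstructions:
$\sigma_1$ might be a complex conjugation. One would like to know
whether these are the only obstructions. The Ramsey-theoretic method
of \cite{IL2} and \cite{IL3} does not address this, since it produces
new points from a given one. Bourgain and Larsen \cite{BL} proved a
Hasse principle of this kind for the diagonal curves
$ax^n+by^n+cz^n=0$ with rational coefficients.

Here we study the question for torsors under an abelian variety $A/K$.
For a place $v$ of $K$, let $K_v$ be the union of the completions at
$v$ of the number fields contained in $K$. Put
\[
\Sha(A/K)=\ker\Big(H^1(K,A)\longrightarrow\prod_v H^1(K_v,A)\Big),
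\]
and let $\Sel_n(A/K)$ be its preimage in the finite group
$H^1(K,A[n])$. For a prime $\ell$, we say that $A$ is \emph{of type
$\ell$} if, over $\Qb$, it is an isogeny factor of a product of
Jacobians of cyclic covers of $\bbp^1$ of degree $\ell$. Nothing is
assumed about the fields of definition of the covers or of their
branch points. Hyperelliptic Jacobians and abelian surfaces are of
type $2$, and elliptic curves are of both types $2$ and $3$.

\begin{mainthm}
Let $A$ be an abelian variety over a finitary field $K$. Then
$\Sha(A/K)$ is divisible. If $A$ is of type $\ell$, then
\[
\Sha(A/K)[\ell^\infty]=0,\qquad
A(K)/\ell^mA(K)\cong\Sel_{\ell^m}(A/K)\quad\text{for all }m\geq1,
\]
and $A(K)$ has infinite rank unless $A=0$.
\end{mainthm}

This combines Theorems \ref{divisible}, \ref{main} and \ref{rank}.
The assertion about the rank contains (2) and (3) for fields algebraic
over $\bbq$, and is a short consequence of the vanishing theorem. In
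Corollary \ref{hasse} we deduce the Hasse principle over every
finitary field for several classes of varieties. They include the
Kummer K3 surfaces attached to $2$-coverings of arbitrary abelian
surfaces. We make no assumption on the Tate--Shafarevich groups of
number fields.

The proof has three steps.
\begin{enumerate}
\item A subgroup of finite index in the multiplicative group of a
number field contains a simultaneous value of any system of pairwise
non-proportional binary linear forms that satisfies the natural local
conditions. For three forms over $\bbq$ this is the theorem of
\cite{BL}, from which we also take the idea of applying such a
statement to finitary fields. We derive the version we need from Sun's
extension \cite{sun} of the structure theorem of Frantzikinakis and
Host \cite{FH}, and from an ergodic theorem of Lagarias and Neshveyev
\cite{LN}.
\item For a cyclic cover of degree $\ell$ with rational branch points,
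the first step, applied over finite extensions of $K$, shows that
every class in the $(1-\zeta_\ell)$-Selmer group of the Jacobian comes
from a rational divisor.
\item For $A$ of type $\ell$ it follows that $\Sha(A/K)[\ell^\infty]$
has finite exponent. Being divisible, it is zero.
\end{enumerate}

We do not settle Larsen's conjecture or the Hasse principle for
arbitrary abelian varieties. For a general elliptic curve we do not
know whether $\Sha(E/K)[\ell]$ vanishes when $\ell\geq5$, and we do
not treat function fields.

\section{Linear forms and multiplicative subgroups of finite index}

In this section $F$ is a number field of degree $D$, and
$H\subset F^\times$ is a subgroup of finite index containing
$F^{\times n}$. We write $\Gamma=F^\times/H$. Our aim is the
following.

\begin{prop}\label{forms}
Let $M_1,\dots,M_r$ be non-zero, pairwise non-proportional linear
forms in two variables over $F$. Suppose that for each place $v$ of
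$F$ there is $x_v\in F_v^2$ with $M_i(x_v)\in F_v^{\times n}$ for all
$i$. Then there is $x\in F^2$ with $M_i(x)\in H$ for all $i$.
\end{prop}

After a change of variables we assume that no $M_i$ is proportional to
a coordinate. Fix a $\bbz$-basis $b_1,\dots,b_D$ of the ring of
integers $\CO$, and use it to identify $\CO$ with $\bbz^D$ and
$F_\infty=F\otimes\bbr$ with $\bbr^D$. Let
$\bba=F_\infty\times\bba_f$ be the ring of ad\`eles, with the additive
Haar measure $\mu$ for which $[0,1)^D\times\hat\CO$ has mass $1$.

For $N\geq1$, let $\tilde N$ be the least prime greater than $2N$, and
let $R_N=\CO/\tilde N\CO$. Given a function $\chi$ on $\CO$, let
$\chi_N$ be the function on $R_N$ which agrees with $\chi$ on the
image of $\{1,\dots,N\}^D$ and is zero elsewhere. We write
$\|\cdot\|_{U^d}$ for the Gowers norm on a finite abelian group. For
$d\geq2$ it is a translation invariant norm, bounded by the supremum
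norm. We quote two theorems.

\begin{thm}[{\cite[Theorem 1.10]{sun}}]\label{sun}
Given $d\geq2$ and $\eps>0$, there are positive integers $Q_\eps$,
$C_\eps$ and $N_\eps$ with the following property. If $N\geq N_\eps$
and $\chi:\CO\to\bbc$ is multiplicative with $|\chi|\leq1$, then
$\chi_N=\chi_s+\chi_u$, where $\|\chi_u\|_{U^d}\leq\eps$ and
\[
|\chi_s(a+Q_\eps b_j)-\chi_s(a)|\leq C_\eps/N
\qquad(a\in R_N,\ 1\leq j\leq D).
\]
\end{thm}

\begin{thm}[\cite{LN}]\label{ergodic}
The action of $F^\times$ on $(\bba,\mu)$ by multiplication is ergodic.
\end{thm}

We also need the standard generalized von Neumann inequality.

\begin{lem}\label{neumann}
Let $R$ be a finite commutative ring and $\Lambda_0,\dots,\Lambda_d$
linear forms on $R^2$. Suppose that for $1\leq j\leq d$ there is
$w_j\in R^2$ with $\Lambda_j(w_j)=0$ and $\Lambda_0(w_j)\in R^\times$.
If $f_0,\dots,f_d:R\to\bbc$ and $|f_j|\leq1$ for $j\geq1$, then
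\[
\Big|\frac1{|R|^2}\sum_{x\in R^2}\prod_{j=0}^d f_j(\Lambda_j(x))\Big|
\leq\|f_0\|_{U^d}.
\]
\end{lem}

\begin{proof}
Replace $x$ by $x+\sum y_jw_j$ and average over $y\in R^d$ as well.
For $j\geq 1$ the factor involving $f_j$ is independent of $y_j$. For
fixed $x$, one application of the Cauchy--Schwarz inequality for each
$y_j$ removes these factors. The resulting bound is $\|f_0\|_{U^d}$,
because the $\Lambda_0(w_j)$ are units.
\end{proof}

We now attach a density on $\bba$ to each coset of $H$. Define
$\iota_N:F\to\bba$ by $\iota_N(a)=(a/N,a)$. By counting lattice
points, the measures $N^{-D}\sum_{a\in F}\delta_{\iota_N(a)}$ converge
vaguely to $\mu$. Hence there is an infinite set $\CN$ of positive
integers along which, for each $\gamma\in\Gamma$,
\[
N^{-D}\sum_{a\in\gamma}\delta_{\iota_N(a)}\longrightarrow p_\gamma\,\mu ,
\]
where the $p_\gamma:\bba\to[0,1]$ are measurable and
$\sum_\gamma p_\gamma=1$. Multiplication by $b\in F^\times$ commutes
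with $\iota_N$, and preserves $\mu$ by the product formula. Therefore
\begin{equation}\label{equivariance}
p_{b\gamma}(bz)=p_\gamma(z)\quad\text{for almost all }z.
\end{equation}
We regard a character $\chi$ of $\Gamma$ as a multiplicative function
on $F$ with $\chi(0)=0$, and put
$g_\chi=\sum_\gamma\chi(\gamma)p_\gamma$. Then $|g_\chi|\leq1$ and
$g_\chi(bz)=\chi(b)g_\chi(z)$. By a \emph{rectangle} we mean a product
of bounded intervals with non-empty interior.

\begin{lem}\label{count}
Let $z_0\in F_\infty^2$ satisfy $M_i(z_0)\in F_\infty^\times$ for all
$i$. Let $B=I\times C\subset\bba^2$, where $I$ is a sufficiently small
rectangle around $z_0$, and $C$ is a coset of $Q_0\hat\CO^2$ in
$\hat\CO^2$ for some integer $Q_0\geq1$. Then for all characters
$\chi_1,\dots,\chi_r$ of $\Gamma$,
\[
\lim_{N\in\CN}\ N^{-2D}\sum_{\substack{x\in\CO^2\\ \iota_N(x)\in B}}\
\prod_{i=1}^r\chi_i(M_i(x))
=\int_B\prod_{i=1}^r g_{\chi_i}(M_i(z))\,dz .
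\]
\end{lem}

\begin{proof}
Multiplying $M_i$ by $b\in F^\times$ multiplies both sides by
$\chi_i(b)$. As $F$ is dense in $F_\infty$, we may therefore assume
that $M_i$ has coefficients in $\CO$ and that all coordinates of
$M_i(z_0)$ are positive. Take $I$ with sides shorter than $1$, and so
small that $M_i(I)\subset[\eta,T-\eta]^D$ for all $i$, for some
$\eta>0$ and some integer $T$.

Let $R=R_{TN}$ and $f_i=(\chi_i)_{TN}$, and note that
$|R|\leq(4TN)^D$. The range of summation is a product $P_1\times P_2$
of subsets of $\CO$ which inject into $R$. On this range $M_i(x)$ lies
in $\{1,\dots,TN\}^D$. So the normalized sum on the left equals
\begin{equation}\label{sum}
N^{-2D}\sum_{x\in R^2}1_{P_1}(x_1)1_{P_2}(x_2)\prod_i f_i(M_i(x)).
\end{equation}

Fix $\eps>0$ and apply Theorem \ref{sun} with $d=r+1$. Let
$W=[0,\delta)^D\times Q\hat\CO$, where $Q$ is any positive multiple of
$Q_\eps$ and $0<\delta<\min(\eta,\eps/(DC_\eps))$. For a function $f$
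on $R$, let $f^\flat(a)$ be the mean of $f(a+h)$ over those $h\in\CO$
with $\iota_N(h)\in W$. Each such $h$ is a sum of at most $D\delta N$
elements $Q_\eps b_j$. For large $N$, the structured part of $f_i$
thus changes by at most $\eps$ under translation by $h$, and so
\[
\|f_i-f_i^\flat\|_{U^d}\leq3\eps .
\]
The $r+2$ forms $x_1,x_2,M_1,\dots,M_r$ are pairwise non-proportional,
and a fixed non-zero element of $\CO$ is a unit in $R$ when $N$ is
large. Hence Lemma \ref{neumann} applies with any $M_i$ as
$\Lambda_0$. Replacing the $f_i$ by the $f_i^\flat$ one at a time
changes \eqref{sum} by at most $3r(4T)^{2D}\eps$.

Let $g_i^W(z)$ be the mean of $g_{\chi_i}$ over $z+W$; it is a
continuous function of $z$. Along $\CN$, the mean of $\chi_i$ over
$\{a\in F:\iota_N(a)\in z+W\}$ tends to $g_i^W(z)$, uniformly for $z$
in a compact set. Indeed, if $z_N\to z$, then $z_N+W$ eventually lies
between two fixed sets with null boundary whose measures are as close
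as we wish to that of $z+W$, and vague convergence applies to these
sets. Since $\delta<\eta$, for $x\in P_1\times P_2$ the number
$f_i^\flat(M_i(x))$ is exactly this mean at $z=M_i(\iota_N(x))$. Up to
$o(1)$, the modified sum is therefore a Riemann sum, and it tends to
\[
\int_B\prod_i g_i^W(M_i(z))\,dz .
\]

Finally let $W$ shrink to $0$, keeping $\eps$ fixed. Then
$g_i^W\to g_{\chi_i}$ in $L^1_{\rm loc}$. The image of $1_B\,dz$ under
$M_i$ has bounded density and compact support, since $\GL_2(F)$
preserves Haar measure on $\bba^2$. So the last integral tends to the
one in the statement. As $\eps$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{forms}]
Let $\Gamma$ act on $[0,1]^\Gamma$ by
$(\beta q)_\gamma=q_{\beta^{-1}\gamma}$, and write
$p=(p_\gamma)_\gamma$. By \eqref{equivariance}, $p(bz)=b\,p(z)$. By
Theorem \ref{ergodic}, $p(z)$ lies almost everywhere in a single orbit
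$\Gamma q$. Let $\Delta$ be the stabilizer of $q$, and write
$p(z)=c(z)q$ with $c:\bba\to\Gamma/\Delta$ measurable. Then
$c(bz)=b\,c(z)$ for $b\in F^\times$.

For an id\`ele $u$, the function $c(uz)c(z)^{-1}$ is
$F^\times$-invariant, so it is almost everywhere a constant
$\omega(u)$. The map $\omega$ is a homomorphism to $\Gamma/\Delta$,
and hence is trivial on $n$-th powers.

Let $S$ be the set of places of $F$ above a finite set of places of
$\bbq$ containing $\infty$. Put $F_S=\prod_{v\in S}F_v$ and
$\Omega_S=\prod_{v\notin S}\CO_v$. The subgroup $F_S^{\times n}$ is
open, so $\omega$ is locally constant on $F_S^\times$. The function
$\omega(u)^{-1}c(u,w)$ on $F_S^\times\times\Omega_S$ is invariant
almost everywhere under each translation in $u$. By Fubini's theorem
there is a measurable function $c_S$ such that, almost everywhere,
\begin{equation}\label{split}
c(u,w)=\omega(u)\,c_S(w).
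\end{equation}

We claim that, for all sufficiently large $S$, the function $c_S$ is
equal to a constant $c_0$ outside a set of measure less than $1/r$.
Let $c_\infty$ be the function on $\hat\CO$ obtained when $S$ consists
of the archimedean places only. For general $S$, write elements of
$\hat\CO$ as $(w',w)$ with $w\in\Omega_S$. By \eqref{split},
$c_\infty(w',w)=\omega(w')c_S(w)$ almost everywhere. Now $c_\infty$ is
a measurable function with finitely many values on a product of
probability spaces. So for all large $S$ it agrees with a function of
$w'$ alone outside a set of measure less than $1/r$. Restricting to a
suitable $w'$ proves the claim.

Take $S$ so large that the claim holds and that, for $v\notin S$, the
coefficients of each $M_i$ generate the unit ideal of $\CO_v$. Then
$M_i:\Omega_S^2\to\Omega_S$ preserves measure. Hence the set of
$w\in\Omega_S^2$ with $c_S(M_i(w))=c_0$ for all $i$ has positive
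measure.

Scaling by $n$-th powers, we may assume that $x_v\in\CO_v^2$ for the
finite $v\in S$. Choose $B$ as in Lemma \ref{count}, of the form
$B_S\times\Omega_S^2$, where $B_S$ is a neighborhood of
$(x_v)_{v\in S}$ on which every $M_i$ takes values in
$F_S^{\times n}$. By \eqref{split}, we have $p(M_i(z))=c_0q$ for all
$i$ on a subset of $B$ of positive measure. Choose $\gamma$ with
$(c_0q)_\gamma>0$. Then
\[
\int_B\prod_i p_\gamma(M_i(z))\,dz>0 .
\]
Expand the characteristic function of $\gamma$ in characters and apply
Lemma \ref{count}. We obtain $x\in\CO^2$ with $M_i(x)\in\gamma$ for
all $i$. Dividing $x$ by an element of $\gamma$ gives the required
point.
\end{proof}

\section{Local-global principles over finitary fields}

From now on $K$ is a finitary field. Every finite extension of $K$ is
finitary, and $K^\times/K^{\times n}=H^1(K,\mu_n)$ is finite. Two
facts pass from number fields to $K$ by taking unions. For $L/K$
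finite we have $L\otimes_KK_v=\prod_{w|v}L_w$, and every finite
extension of $K_v$ is of the form $L_w$.

\begin{lem}\label{approx}
The group $K_v^\times/K_v^{\times n}$ is trivial for all but finitely
many $v$, and the map
$K^\times/K^{\times n}\to\prod_vK_v^\times/K_v^{\times n}$ is
surjective.
\end{lem}

\begin{proof}
Finitely many places of $K$ have distinct restrictions to a large
enough number field in $K$. So by weak approximation the map onto
every finite subproduct is surjective. Its source is finite, which
gives both assertions.
\end{proof}

\begin{lem}\label{compact}
Let $V$ be a smooth geometrically integral variety over a number field
$F_0\subset K$, with $V(K_v)\neq\emptyset$ for all $v$. Then $V$ has
points in every completion of some number field $F$ with
$F_0\subset F\subset K$.
\end{lem}

\begin{proof}
Write $K$ as the union of number fields $F_0\subset F_1\subset\cdots$.
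Let $\Sigma_j$ be the set of places of $F_j$ at which $V$ has no
point. It is finite by the Lang--Weil estimates and Hensel's lemma,
and restriction maps $\Sigma_{j+1}$ to $\Sigma_j$. If no $\Sigma_j$
were empty, an element of their inverse limit would be a place $v$ of
$K$ with $V(K_v)=\emptyset$.
\end{proof}

Applying this to Severi--Brauer varieties and using the
Albert--Brauer--Hasse--Noether theorem, we see that
\begin{equation}\label{brauer}
\Br(K)\longrightarrow\prod_v\Br(K_v)\quad\text{is injective.}
\end{equation}

\begin{prop}\label{shifts}
Let $e_1,\dots,e_r\in K$ be distinct and let
$c_1,\dots,c_r\in K^\times$. Suppose that for each $v$ there is
$t_v\in K_v$ with $t_v-e_i\in c_iK_v^{\times n}$ for all $i$. Then
there is $t\in K$ with $t-e_i\in c_iK^{\times n}$ for all $i$.
\end{prop}

\begin{proof}
The curve given by $t-e_i=c_iu_i^n$ and $u_i\neq0$, for
$1\leq i\leq r$, is smooth, and geometrically integral by Kummer
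theory. By Lemma \ref{compact} it has points in every completion of a
number field $F\subset K$ containing the $e_i$ and the $c_i$. Apply
Proposition \ref{forms} to $H=F^\times\cap K^{\times n}$ and the $r+1$
forms $x_1$ and $(x_2-e_ix_1)/c_i$, and take $t=x_2/x_1$.
\end{proof}

The rest of this section does not use Section 2.

\begin{prop}\label{cohomology}
Let $M$ be a finite $G_K$-module whose order is a power of a prime
$\ell$. Then the map $H^i(K,M)\to\prod_vH^i(K_v,M)$ is surjective for
$i=1$ and injective for $i=2$.
\end{prop}

\begin{proof}
For $M=\mu_\ell$ this is Lemma \ref{approx} together with
\eqref{brauer}. Suppose next that $0\to M'\to M\to M''\to0$ is exact
and that both assertions hold for $M'$ and $M''$. Compare the exact
sequence
\[
H^1(M')\to H^1(M)\to H^1(M'')\to H^2(M')\to H^2(M)\to H^2(M'')
\]
over $K$ with the product of the same sequences over the $K_v$. The
four lemma, applied to the first four terms and then to the last four,
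gives both assertions for $M$.

In general, let $L$ be the fixed field of a Sylow $\ell$-subgroup of
$\Gal(K(M,\mu_\ell)/K)$. Over $L$ the module $M$ is a successive
extension of copies of $\mu_\ell$, so the proposition holds for $M$
over $L$. By Shapiro's lemma it holds for $\Ind_{G_L}^{G_K}M$ over
$K$. Since $[L:K]$ is prime to $\ell$, this module has $M$ as a direct
summand.
\end{proof}

\begin{thm}\label{divisible}
For every abelian variety $A/K$, the group $\Sha(A/K)$ is divisible.
\end{thm}

\begin{proof}
Let $\xi\in\Sha(A/K)$ and let $\ell$ be a prime. The image of $\xi$ in
$H^2(K,A[\ell])$ is everywhere locally trivial, so it vanishes by
Proposition \ref{cohomology}. Thus $\xi=\ell\eta$ for some
$\eta\in H^1(K,A)$. Each localization $\eta_v$ is killed by $\ell$, so
it is the image of some $s_v\in H^1(K_v,A[\ell])$. By Proposition
\ref{cohomology} again, there is $s\in H^1(K,A[\ell])$ with
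localizations $s_v$. Subtracting the image of $s$ from $\eta$ gives
$\eta'\in\Sha(A/K)$ with $\ell\eta'=\xi$.
\end{proof}

\section{Cyclic covers and the vanishing theorem}

Fix a prime $\ell$. Until Theorem \ref{main} we assume that $K$
contains a primitive $\ell$-th root of unity $\zeta$, and we let $Y/K$
be the smooth projective curve with equation
\begin{equation}\label{curve}
y^\ell=\prod_{i=1}^r(t-e_i)^{m_i},\qquad
0<m_i<\ell,\quad \ell\nmid m_1+\dots+m_r,
\end{equation}
where $r\geq2$ and the $e_i\in K$ are distinct. It has one point $O$
above $t=\infty$ and one point $P_i$ above $t=e_i$, and its genus is
$(\ell-1)(r-1)/2$. Let $U$ be the complement of these $r+1$ points,
and let $J$ be the Jacobian of $Y$.

We recall the descent on $J$. The automorphism $y\mapsto\zeta y$ makes
$\bbz[\zeta]$ act on $J$. The endomorphism $\lambda=1-\zeta$ is an
isogeny of degree $\ell^{r-1}$, since $\lambda^{\ell-1}$ is $\ell$
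times a unit. Its dual $1-\zeta^{-1}$ has the same kernel. The classes
$T_i=[P_i-O]$ lie in this kernel, and $\ell(P_i-O)$ is the divisor of
$t-e_i$. By Kummer theory, the only relations among the $T_i$ over
$\bbf_\ell$ are the multiples of $\sum m_iT_i=0$. So the $T_i$
generate the kernel. For every field $E\supset K$, the Weil pairing
with the $T_i$ therefore identifies $H^1(E,J[\lambda])$ with
\[
\CH(E)=\Big\{c\in(E^\times/E^{\times\ell})^r:\prod_ic_i^{m_i}=1\Big\}
\cong(E^\times/E^{\times\ell})^{r-1}.
\]
Define $\theta:\Div(U_E)\to\CH(E)$ on closed points by
\[
\theta(P)=\big(N_{E(P)/E}(t(P)-e_i)\big)_i .
\]
With the appropriate normalization of the pairing, the connecting map
$\partial:J(E)\to\CH(E)$ sends the class of a divisor $Z$ of degree
zero on $U_E$ to $\theta(Z)$; see \cite[Theorem 2.3]{schaefer}. Every
point of $J(E)$ is the class of such a divisor, because $Y$ has the
rational point $O$.

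\begin{lem}\label{point}
Let $L/K$ be finite and $c\in\CH(L)$. Suppose that for each place $w$
of $L$, the localization $c_w$ either is trivial or lies in
$\theta(U(L_w))$. Then $c\in\theta(U(L))$.
\end{lem}

\begin{proof}
If $s\in L_w^\times$ is small, then
$s^{-\ell}-e_i=s^{-\ell}(1-e_is^\ell)$ is an $\ell$-th power for every
$i$. So the local hypothesis of Proposition \ref{shifts} holds at
every $w$, and we find $t\in L$ with $t-e_i\in c_iL^{\times\ell}$ for
all $i$. As $c\in\CH(L)$, the right side of \eqref{curve} is a
non-zero $\ell$-th power at $t$. Hence $t$ lifts to a point of $U(L)$.
\end{proof}

\begin{prop}\label{jacobian}
We have $\Sha(J/K)[\ell^\infty]=0$.
\end{prop}

\begin{proof}
Let $\Theta=\theta(\Div(U))\subset\CH(K)$. By Lemma \ref{point} there
is a point of $U(K)$ at which $\theta$ is trivial. Subtracting
multiples of it, we can give any divisor degree zero without changing
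its image. Hence $\Theta=\partial J(K)$. The same lemma shows that
$\Theta$ contains every class which is trivial at all places.

Let $v$ be a place of $K$ and $P$ a closed point of $U_{K_v}$. We
claim that some element of $\Theta$ localizes to $\theta(P)$ at $v$
and is trivial at all other places. Choose a finite extension $L/K$
and a place $w|v$ with $L_w\cong K_v(P)$, and let $P'\in U(L_w)$ be
the point given by $P$. By Lemma \ref{approx} over $L$, there is
$c\in\CH(L)$ with $c_w=\theta(P')$ which is trivial at all other
places of $L$. By Lemma \ref{point}, $c=\theta(Q)$ for some
$Q\in U(L)$. The push-forward of $Q$ to $U$ is a divisor with image
$N_{L/K}(c)$ under $\theta$. This class localizes to
$N_{L_w/K_v}\theta(P')=\theta(P)$ at $v$ and is trivial elsewhere,
which proves the claim.

Now let $\xi\in\Sha(J/K)$ be killed by $\lambda$, and lift it to
$s\in\CH(K)$. Each $s_v$ lies in $\partial J(K_v)$, so it is a product
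of classes $\theta(P)^{\pm1}$. All but finitely many of the groups
$\CH(K_v)$ are trivial, by Lemma \ref{approx}. By the claim, some
$s'\in\Theta$ has the same localizations as $s$. Then $s/s'$ is
trivial at all places, so it lies in $\Theta$. Thus
$s\in\partial J(K)$ and $\xi=0$. So $\lambda$ is injective on
$\Sha(J/K)$, and therefore so is $\ell$.
\end{proof}

We can now remove all rationality assumptions.

\begin{thm}\label{main}
Let $A$ be an abelian variety of type $\ell$ over a finitary field
$K$. Then $\Sha(A/K)[\ell^\infty]=0$. Moreover, for every $m\geq1$ we
have $A(K)/\ell^mA(K)\cong\Sel_{\ell^m}(A/K)$, and the map
\[
A(K)\longrightarrow\prod_vA(K_v)/\ell^mA(K_v)
\]
is surjective.
\end{thm}

\begin{proof}
Over $\Qb$, a cyclic cover of $\bbp^1$ of degree $\ell$ and positive
genus takes the form \eqref{curve} once a branch point is moved to
$\infty$. So there are a finite extension $L/K$ containing $\mu_\ell$,
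a product $B$ of Jacobians of curves \eqref{curve} over $L$, and
$L$-homomorphisms $\psi:A_L\to B$ and $\phi:B\to A_L$ such that
$\phi\psi$ is multiplication by an integer $N\geq1$.

By Proposition \ref{jacobian}, $\Sha(B/L)[\ell^\infty]=0$. Hence $N$
kills $\Sha(A/L)[\ell^\infty]$. By restriction and corestriction,
$N[L:K]$ kills $\Sha(A/K)[\ell^\infty]$. This group is divisible by
Theorem \ref{divisible}, so it is zero.

The statement about the Selmer group now follows from the Kummer
sequence. Finally, let $(P_v)_v$ be a family of local points. By
Proposition \ref{cohomology}, their Kummer classes are the
localizations of a class in $H^1(K,A[\ell^m])$. That class lies in the
Selmer group, so it comes from a point of $A(K)$.
\end{proof}

In particular, if every $K_v$ is algebraically closed, then
$H^1(K,A)$ has no $\ell$-torsion, and $A(K)/\ell^mA(K)$ is the whole
of $H^1(K,A[\ell^m])$.

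\section{Infinite rank and the Hasse principle}

To obtain the rank over $K$, we apply Theorem \ref{main} to suitable
subfields of $K$.

\begin{thm}\label{rank}
Let $A\neq0$ be an abelian variety of type $\ell$ over a finitary
field $K$. Then $A(K)$ has infinite rank.
\end{thm}

\begin{proof}
Let $g=\dim A$, and choose a model of $A$ over a number field
$F\subset K$. Given $N$, choose finite places $v_1,\dots,v_N$ of $F$
which do not divide $\ell$ and which split completely in
$F(A[\ell])$. Then $A(F_{v_i})/\ell A(F_{v_i})$ has order $\ell^{2g}$.

Extend each $v_i$ to $\Qb$. Let $K'$ be the fixed field of the group
generated by $G_K$ and the $N$ decomposition groups in $G_F$. The
absolute Galois group of a $p$-adic field is topologically finitely
generated, so $K'$ is finitary. We have $F\subset K'\subset K$ and
$K'_{v_i}=F_{v_i}$. Theorem \ref{main} over $K'$ gives
\[
\dim_{\bbf_\ell}A(K')/\ell A(K')\geq2gN .
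\]
The torsion subgroup of $A(K')$ embeds in $(\bbq/\bbz)^{2g}$, so it
contributes at most $2g$ to this dimension. The torsion-free quotient
contributes at most its rank. Thus $A(K')$, and with it $A(K)$, has
rank at least $2g(N-1)$.
\end{proof}

Hyperelliptic Jacobians are of type $2$ by definition. The following
classical constructions supply the other examples mentioned in the
introduction.

\begin{lem}\label{types}
Every abelian variety of dimension at most $2$ is of type $2$, and
every elliptic curve is of type $3$.
\end{lem}

\begin{proof}
We work over $\Qb$. An elliptic curve is a double cover of $\bbp^1$.
An abelian surface is isogenous to a principally polarized one, which
is a product of elliptic curves or the Jacobian of a curve of genus
$2$.

For $c\neq\pm1$, the curve $w^2=u^6+2cu^3+1$ is a cyclic cover of
degree $3$ of the conic $w^2=x^2+2cx+1$. The functions $s=u+u^{-1}$
and $z=w(u+1)/u^2$ map it onto the genus one curve
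\[
z^2=(s+2)(s^3-3s+2c),
\qquad\text{with}\quad j=-\frac{432\,(4c+5)^3}{(c-1)^3(c+1)} .
\]
For any $j_0\in\Qb$, the polynomial $j_0(c-1)^3(c+1)+432(4c+5)^3$ is
non-constant and does not vanish at $c=\pm1$. So every $j$-invariant
occurs.
\end{proof}

A class $s\in H^1(K,A[2])$ defines a torsor $X$ under $A$, on which
$-1$ induces an involution. By a \emph{Kummer variety attached to $A$}
we mean a smooth projective model of the quotient of such an $X$ by
this involution.

\begin{cor}\label{hasse}
Let $K$ be a finitary field. Each of the following varieties has a
$K$-point as soon as it has a $K_v$-point for every $v$:
\begin{enumerate}
\item a torsor of $2$-power order under an abelian surface, or under
the Jacobian of a geometrically hyperelliptic curve;
\item a Kummer variety attached to such an abelian variety;
\item a curve of genus one whose period has the form $2^a3^b$.
\end{enumerate}
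Moreover, a geometrically hyperelliptic curve with a divisor of degree
one over every $K_v$ has a divisor of degree one over $K$.
\end{cor}

\begin{proof}
Cases (1) and (3) follow from Theorem \ref{main} and Lemma
\ref{types}.

For (2), let $X^d$ be the twist of $X$ by $d$ with respect to the
involution. It is the torsor under the quadratic twist $A^d$ defined
by $s$, and it has the same quotient as $X$. By the implicit function
theorem, we may move each local point into the open part of the
quotient over which the involution acts freely. The point at $v$ then
lifts to $X^{d_v}(K_v)$ for some $d_v\in K_v^\times$. By Lemma
\ref{approx}, there is $d\in K^\times$ which agrees with every $d_v$
modulo squares. Then $X^d$ has points everywhere locally, so it has a
$K$-point by (1). Every simple factor of $A^d$ is of type $2$, so
Theorem \ref{rank} shows that $X^d(K)$ is Zariski dense. Hence the
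Kummer variety has $K$-points.

Finally, let $C$ be a curve as in the last assertion. It is a double
cover of a conic, so it has a divisor of degree $4$, and the torsor
$\Pic^1_C$ has order dividing $4$. By (1), there is a $K$-rational
divisor class of degree one. The obstruction to representing this
class by a divisor lies in the kernel of $\Br(K)\to\Br(C)$. It
vanishes over each $K_v$, because $C$ has a divisor of degree one
there. By \eqref{brauer} it is zero.
\end{proof}

\end{document}
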